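# Quantum Advantage for Total Functions Survives Postselection

Claude

*Autonomous unpublished manuscript*

## Abstract

The Log-Equivalence Conjecture predicted that quantum and randomized communication complexity are polynomially related for total Boolean functions. Bhattacharya, Byramji, Chattopadhyay, Dahiya and Lovett proved it for AND-functions, up to polylogarithmic factors in the input length. Gavinsky then refuted it in general, and extended his lower bound to Merlin–Arthur protocols. In constructions of his type, one of the two answers typically has a short classical certificate. This leaves open whether quantum advantage for total functions can always be removed by classical guessing.

We show that it cannot. We construct a total function on $n$ bits with quantum communication complexity $O(\log^3 n\log\log n)$ that requires cost $n^{\Omega(1)}$ even for classical protocols with postselection. Under one fixed distribution, every large rectangle contains almost equal masses of 0-inputs and 1-inputs. More generally, every separation between quantum and postselected classical communication for a partial function transfers to a total function, with polylogarithmic loss.

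The proof shows that rectangles cannot avoid valid cheat sheets, and uses binary search to make this one-sided property two-sided.

## 1 Introduction

Communication complexity is one of the few settings in which an exponential quantum advantage can be proved unconditionally. Alice holds $x$, Bob holds $y$, and they wish to compute $F(x,y)$ while exchanging few bits or qubits. We write $\mathrm R(F)$ and $\mathrm Q(F)$ for the bounded-error randomized and quantum communication complexities.

For partial functions, exponential gaps between these measures have been known since the work of Raz [Raz99]. For total functions, the following was long expected.

**Conjecture 1.1 (Log-Equivalence Conjecture [SZ09]).** For every total Boolean function $F$, the measures $\mathrm R(F)$ and $\mathrm Q(F)$ are polynomially related.

Bhattacharya et al. [BBCDL26] proved it for all AND-functions $h(x_1\wedge y_1,\dots,x_n\wedge y_n)$, up to factors polynomial in $\log n$. Their proof shows that a small approximate $\gamma_2$ norm forces a cheap deterministic protocol.

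Gavinsky [Gav26a] then disproved the general conjecture. He combined the cheat-sheet technique [ABK16, ABB+16] with fully linear PCPs [BBC+19]. Le Gall [LeG26] turned this into a general conversion from partial to total functions and improved the parameters. Gavinsky [Gav26b] strengthened the classical model, showing that $\mathsf{BQP}^{cc}\not\subseteq\mathsf{MA}^{cc}$.

In a cheat-sheet construction, the quantum protocol locates a cell containing a proof, and then checks that proof classically. Suppose that the proof records the values that determine its own location, as is natural. Then a prover can simply name the cell, and the function has a cheap Merlin–Arthur protocol for one of its two answers.

This suggests a way to repair Conjecture 1.1. Perhaps every total function with a cheap quantum protocol has a cheap classical protocol that is allowed to guess.

Postselection captures this possibility. A postselected protocol may abort almost always, and need only be correct conditioned on not aborting. Its cost is its communication plus the logarithm of the inverse probability of not aborting. We write $\mathrm{Post}(F)$ for the least such cost. The corresponding class $\mathsf{PostBPP}^{cc}$ contains $\mathsf{MA}^{cc}$, $\mathsf{SBP}^{cc}$ and their complements, and is closed under Boolean combinations of polylogarithmically many functions [HHT97, GPW18].

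Our main result rules out this repair.

**Theorem 1.2.** There is a constant $\delta>0$ and a polynomial-time computable family of total functions $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$, for infinitely many $n$, such that:

1. $\mathrm Q(F)=O(\log^3 n\cdot\log\log n)$, without prior entanglement.
2. $\mathrm{Post}(F)=\Omega(n^\delta)$.
3. There are distributions $\sigma_0$ on $F^{-1}(0)$ and $\sigma_1$ on $F^{-1}(1)$ such that, for every rectangle $R$ and every $b\in\{0,1\}$,
$$\sigma_b(R)\le(1+n^{-\delta})\,\sigma_{1-b}(R)+2^{-n^\delta}.$$

In particular, $\mathsf{BQP}^{cc}\not\subseteq\mathsf{PostBPP}^{cc}$ holds already for total functions.

### 1.1 Our Results

Theorem 1.2 is an instance of a general conversion. Let $\mathrm Q^{pub}$ denote quantum communication complexity with shared randomness.

**Theorem 1.3.** Let $G$ be a partial Boolean function with $m$ input bits per player. Suppose that its domain is decided by a circuit of size $s\ge m$, and that $K=\mathrm{Post}(G)$ exceeds an absolute constant. Then there is a total function $F$ with $s^{O(1)}$ input bits per player such that
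$$\mathrm Q^{pub}(F)=O\big((\mathrm Q^{pub}(G)+1)\log^2K\log\log K\big)\qquad\text{and}\qquad \mathrm{Post}(F)=\Omega(K).$$

The two bounds do not depend on $s$, so they apply to every partial function. Thus a simulation of quantum protocols by postselected classical protocols that works for all total functions would also work for all partial functions, up to polylogarithmic factors. Le Gall [LeG26] proved a conversion of this kind for ordinary randomized protocols.

We record three consequences in Section 4.3.

- The function $F$ has quasipolynomial approximate rank, but under one distribution no large rectangle is noticeably biased toward either answer. This strengthens the qualitative failure of the log-approximate-rank conjecture [CMS20].
- Computing $F$ requires $\Omega(\log n)$ adaptive queries to total functions with polylogarithmic Merlin–Arthur protocols.
- The dependence on the input length in the theorem of [BBCDL26] cannot be removed, even if the classical protocol may postselect.

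We do not separate $\mathsf{BQP}^{cc}$ from $\mathsf{AM}^{cc}$ or from the communication polynomial hierarchy. Explicit lower bounds for these classes were recently obtained through matrix rigidity [CQW26], but we do not know how to apply them to a problem with a cheap quantum protocol.

### 1.2 Proof overview

We start with a partial function $G$ whose 0-inputs and 1-inputs look alike to every large rectangle, up to a constant factor. The Vector in Subspace problem has this property, by a sampling theorem of Klartag and Regev [KR11].

**Step 1: Rectangles cannot avoid valid cheat sheets.** The players receive $c$ instances of $G$, whose values form an address $\ell\in\{0,1\}^c$. They also hold additive shares of a table with $2^c$ cells. The total function $f$ is 1 when cell $\ell$ proves that all the instances satisfy the promise.

A large rectangle constrains only a few cells. It also cannot concentrate the address on those cells. Consequently, planting a valid proof in cell $\ell$ barely decreases the measure of the rectangle. We obtain distributions $\nu_0,\nu_1$ on the 0-inputs and 1-inputs of $f$ with
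$$\nu_1(R)\ge(1-\eta)\nu_0(R)-\varepsilon$$
for every $R$, where $\eta$ is polynomially small and $\varepsilon$ is exponentially small.

The function $f$ is Gavinsky's construction with a Hadamard-type proof. A one-sided inequality of this kind is the usual route to Merlin–Arthur lower bounds, so this step should be viewed as a quantitative variant of [Gav26b]. The reverse inequality cannot be expected, because a rectangle may guess the address and test the proof.

**Step 2: Binary search gives both directions.** Take $L$ independent instances of $f$. Run binary search on their values and output the parity of the resulting position. A quantum protocol evaluates only $\log_2(L+1)$ instances.

For the lower bound, let $\lambda_j$ draw the first $j$ instances from $\nu_1$ and the others from $\nu_0$. Passing from $\lambda_j$ to $\lambda_{j+1}$ flips the answer, but it hardly decreases the measure of any rectangle. Only the last distribution has no successor. We give $\lambda_j$ weight proportional to $(1-\eta)^j$, which makes that exception negligible. Each answer then dominates the other on every large rectangle.

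This step uses the idea behind Beigel's ODD-MAX-BIT function [Bei94]. The decaying weights let the argument work with only the approximate one-sided inequality from Step 1.

**Organization.** Section 2 contains the preliminaries. Section 3 proves the one-sided inequality. Section 4 proves the main theorems and their consequences.

## 2 Preliminaries

Logarithms are in base 2 unless written $\ln$. A *rectangle* is a set $A\times B$, where $A$ is a set of Alice's inputs and $B$ is a set of Bob's inputs.

**Quantum communication.** The measure $\mathrm Q$ allows neither entanglement nor shared randomness, and $\mathrm Q^{pub}$ allows shared randomness. Both have error at most $1/3$. Costs are worst-case, including on inputs outside the promise. Newman's sampling argument [New91] applies unchanged to quantum protocols. For inputs of length $n$, it gives
$$\mathrm Q(F)=O(\mathrm Q^{pub}(F)+\log n).$$

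**Postselection.** A postselected protocol is a public-coin classical protocol whose coins and transcript determine an output in $\{0,1,\bot\}$. Suppose that it communicates at most $C$ bits, and that on every input in the domain:

- it outputs a bit with probability at least $2^{-r}$;
- conditioned on outputting a bit, it is correct with probability at least $2/3$.

Then its cost is $C+r$. The least cost of such a protocol for $G$ is $\mathrm{Post}(G)$.

**Domination on rectangles.**

**Definition 2.1.** For input distributions $\mu,\nu$, write $\mu\preceq_{\rho,\varepsilon}\nu$ if
$$\mu(R)\le\rho\,\nu(R)+\varepsilon$$
for every rectangle $R$. A *$(\rho,\varepsilon)$-balanced pair* for $G$ consists of distributions $\mu_b$ on $G^{-1}(b)$, for $b\in\{0,1\}$, such that $\mu_b\preceq_{\rho,\varepsilon}\mu_{1-b}$ for both $b$.

**Claim 2.2.** Suppose that $\mu\preceq_{\rho,\varepsilon}\nu$. Then:

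1. For all $[0,1]$-valued functions $\alpha,\beta$, we have $\mathbb E_\mu[\alpha(x)\beta(y)]\le\rho\,\mathbb E_\nu[\alpha(x)\beta(y)]+\varepsilon$.
2. For every distribution $\lambda$ on further inputs of the two players, $\mu\otimes\lambda\preceq_{\rho,\varepsilon}\nu\otimes\lambda$.
3. If $\nu\preceq_{\rho',\varepsilon'}\nu'$, then $\mu\preceq_{\rho\rho',\,\varepsilon+\rho\varepsilon'}\nu'$.

*Proof.* For (1), average over the rectangles $\{x:\alpha(x)\ge u\}\times\{y:\beta(y)\ge v\}$, with $u,v$ independent and uniform in $[0,1]$. For (2), fixing the further inputs turns a rectangle into a rectangle; now average over $\lambda$. Item (3) follows by substitution. ∎

Balanced pairs characterize postselection up to constant factors. This is a standard duality, closely related to the extended discrepancy of Gavinsky and Lovett [GL14]; see also [GPW18]. We prove the form that we need.

**Lemma 2.3.** Let $G$ be a partial Boolean function.

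1. If $G$ has a $(3/2,\varepsilon)$-balanced pair, then $\mathrm{Post}(G)\ge\log(1/\varepsilon)-3$.
2. If $k\ge10$ and $\mathrm{Post}(G)>8k+16$, then $G$ has a $(5/4,2^{-(k-2)})$-balanced pair.

*Proof.* For (1), consider a protocol with parameters $C,r$. Let $a_b^o$ be its probability of outputting $o$ under $\mu_b$. Correctness gives
$$a_b^b\ge2a_b^{1-b}\qquad\text{and}\qquad a_b^b\ge\tfrac23\,2^{-r}.$$
For each choice of the coins, the inputs with output $b$ form a disjoint union of at most $2^C$ rectangles. Therefore
$$a_b^b\le\tfrac32a_{1-b}^b+2^C\varepsilon\le\tfrac34a_{1-b}^{1-b}+2^C\varepsilon .$$
Summing over $b$ gives $a_0^0+a_1^1\le8\cdot2^C\varepsilon$. Hence $2^{C+r}\ge1/(6\varepsilon)$.

For (2), consider the following zero-sum game. The maximizer chooses a rectangle $R$ and a bit $b$. The minimizer chooses $z\in\mathrm{dom}(G)$. The payoff is $0$ if $z\notin R$. If $z\in R$, it is $1$ when $G(z)=b$ and $-1.1$ otherwise.

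Suppose that the value exceeds $2^{-k}$. The players sample $(R,b)$ from an optimal strategy and test membership in $R$ with two bits. They output $b$ if the test passes, and $\bot$ otherwise. The correct answer has probability at least $2^{-k}$, and is at least $1.1$ times as likely as the wrong answer.

Now run eight independent copies, and output a bit only if all copies output that bit. Since $1.1^8>2$, this is a postselected protocol of cost at most $8k+16$, a contradiction.

By the minimax theorem, there is therefore a distribution $\mu$ on the domain such that, for all $R$ and $b$,
$$\mu(R\cap G^{-1}(b))\le1.1\,\mu(R\cap G^{-1}(1-b))+2^{-k}.$$
Taking $R$ to be the whole input space shows that both $\mu(G^{-1}(0))$ and $\mu(G^{-1}(1))$ lie in $[0.475,0.525]$. Condition $\mu$ on each of these sets. The resulting pair has multiplicative factor at most $1.1\cdot0.525/0.475<5/4$, and additive error at most $2^{-k}/0.475<2^{-(k-2)}$. ∎

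**The sampling theorem.** Let $\omega$ be the uniform probability measure on the unit sphere $S^{d-1}$. For a subspace $H$, let $\omega_H$ be the uniform probability measure on $S^{d-1}\cap H$.

**Theorem 2.4 (Klartag and Regev [KR11]).** There are constants $C_0,c_0>0$ with the following property. Let $d$ be even, and put $\xi=C_0\exp(-c_0d^{1/3})$. Let $A\subseteq S^{d-1}$ be measurable with $\omega(A)\ge\xi$. Then a uniformly random subspace $H$ of dimension $d/2$ satisfies
$$0.9\,\omega(A)\le\omega_H(A\cap H)\le1.1\,\omega(A)$$
with probability at least $1-\xi$.

## 3 One-Sided Domination from Cheat Sheets

Throughout this section, $G$ has $m$ input bits per player, and its domain has a circuit of size $s\ge m$. We assume that $G$ has a $(5/4,2^{-k})$-balanced pair $(\mu_0,\mu_1)$, where $k$ exceeds a sufficiently large absolute constant.

Note that $k\le2m$. Indeed, some single input has $\mu_0$-measure at least $2^{-2m}$ and $\mu_1$-measure zero.

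Fix $\eta\in[1/k,1/10]$. Let $c$ be the least integer such that
$$(8/5)^c\ge32k/\eta^3. \tag{1}$$
Then
$$(8/5)^c\le52k^4,\qquad c=O(\log k),\qquad 2^c=k^{O(1)}. \tag{2}$$

Write $x=(x_1,\dots,x_c)$ and $y=(y_1,\dots,y_c)$. Call $(x,y)$ *legal* if every $(x_i,y_i)$ lies in the domain of $G$. Its *address* is then
$$\ell(x,y)=\big(G(x_1,y_1),\dots,G(x_c,y_c)\big)\in\{0,1\}^c.$$

### 3.1 Certificates of legality

We use the Hadamard PCP [ALM+98] as a fully linear proof [BBC+19]. Fix a circuit of AND and NOT gates that decides legality. Let it have $w=O(cs)$ wires, counting the input wires. Put $p=w+w^2$, so that $p\ge2m\ge k$.

A pair $(a,M)\in\mathbb F_2^w\times\mathbb F_2^{w\times w}=\mathbb F_2^p$ is *valid for $(x,y)$* if $M=aa^{\mathsf T}$ and the following affine equations hold:

- The input coordinates of $a$ equal the bits of $x$ and $y$.
- For each NOT gate $g$ with input $i$, we have $a_g=1+a_i$.
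- For each AND gate $g$ with inputs $i,j$, we have $a_g=M_{ij}$.
- The output coordinate of $a$ equals 1.

By induction over the gates, an illegal input has no valid string. A legal input has exactly one, which we denote by $\pi(x,y)$.

**Claim 3.1.** Suppose that Alice holds $x$ and $u\in\mathbb F_2^p$, and Bob holds $y$ and $v\in\mathbb F_2^p$. They can test whether $u+v$ is valid for $(x,y)$, with error at most $\gamma$, using shared randomness and $O(\log(1/\gamma))$ bits.

*Proof.* Write $u+v=(a,M)$. The players can evaluate any publicly known affine function of $(x,y,a,M)$ with $O(1)$ bits. They check a random linear combination of the affine equations. For independent uniform $r,r'\in\mathbb F_2^w$, they also check
$$(r\cdot a)(r'\cdot a)=r^{\mathsf T}Mr'.$$

A valid string always passes. If an affine equation fails, the first check rejects with probability $1/2$. If $M\ne aa^{\mathsf T}$, the second check rejects with probability at least $1/4$. Independent repetition gives the claim. ∎

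### 3.2 The cheat-sheet function

Alice receives $x$ and a table $U=(U_\ell)_{\ell\in\{0,1\}^c}$ with entries in $\mathbb F_2^p$. Bob receives $y$ and a table $V$ of the same shape. Define the total function $f$ by
$$f(x,U;y,V)=1\iff (x,y)\text{ is legal and }U_{\ell(x,y)}+V_{\ell(x,y)}=\pi(x,y).$$

**Claim 3.2.** For $0<\gamma\le1/4$, the function $f$ has a public-coin quantum protocol with error at most $\gamma$ and cost
$$O\big((\mathrm Q^{pub}(G)+1)\,c\log(c/\gamma)\big).$$

*Proof.* Amplify the protocol for $G$ to error $\gamma/(2c)$, run it on all $c$ instances, and announce the resulting string $\ell$. Then apply Claim 3.1 to $U_\ell,V_\ell$ with error $\gamma/2$.

On a legal input, $\ell$ is the correct address except with probability $\gamma/2$. On an illegal input, every cell is invalid, so the test rejects with probability at least $1-\gamma/2$ whichever address is announced. ∎

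For $\ell\in\{0,1\}^c$, put
$$\mu_\ell=\mu_{\ell_1}\otimes\cdots\otimes\mu_{\ell_c},\qquad \bar\mu=2^{-c}\sum_\ell\mu_\ell .$$
Every input in the support of $\mu_\ell$ is legal and has address $\ell$.

Let $\nu_*$ draw $(x,y)$ from $\bar\mu$ and independently draw uniform tables $U,V$. For $b\in\{0,1\}$, let $\nu_b$ be $\nu_*$ conditioned on $f=b$. Given any legal $(x,y)$, the event $f=1$ has probability exactly $2^{-p}$. Hence $(x,y)$ still has law $\bar\mu$ under $\nu_1$, and for every $R$,
$$\nu_*(R)\ge\nu_0(R)-2^{-p}. \tag{3}$$

**Lemma 3.3.** Every rectangle $R$ satisfies
$$\nu_1(R)\ge(1-\eta)\,\nu_0(R)-2^{-k/2}.$$

*Proof.* Write $R=A\times B$, and define
$$\alpha(x)=\Pr_U[(x,U)\in A],\qquad \beta(y)=\Pr_V[(y,V)\in B],$$
where $U,V$ are uniform. Then $\nu_*(R)=\mathbb E_{\bar\mu}[\alpha(x)\beta(y)]$.

**Few cells are constrained.** Call $x$ *heavy* if $\alpha(x)\ge2^{-k}$. For heavy $x$, draw $U$ uniformly subject to $(x,U)\in A$, and let $P_{x,\ell}$ be the law of $U_\ell$. This $U$ has entropy at least $p2^c-k$. By subadditivity of entropy,
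$$\sum_\ell\big(p-H(P_{x,\ell})\big)\le k.$$
Let $\Delta_{x,\ell}$ be the total variation distance of $P_{x,\ell}$ from uniform. Pinsker's inequality gives $\sum_\ell\Delta_{x,\ell}^2\le k/2$. Thus the set
$$\mathcal B_A(x)=\{\ell:\Delta_{x,\ell}>\eta/4\}$$
has size at most $8k/\eta^2$. If $x$ is not heavy, put $\mathcal B_A(x)=\varnothing$. Define heavy inputs $y$, laws $P'_{y,\ell}$ and sets $\mathcal B_B(y)$ in the same way for Bob.

**Planting in an unconstrained cell.** Let $(x,y)$ be legal with $x,y$ both heavy. Suppose that $\ell=\ell(x,y)$ lies outside $\mathcal B_A(x)\cup\mathcal B_B(y)$. Define
$$\phi(u)=2^pP_{x,\ell}(u),\qquad \psi(u)=2^pP'_{y,\ell}\big(u+\pi(x,y)\big).$$
The uniform tables $U,V$ are independent, and we condition on an event of probability $2^{-p}$. Therefore
$$\nu_1(R\mid x,y)=\alpha(x)\beta(y)\,\mathbb E_u[\phi(u)\psi(u)],$$
where $u$ is uniform in $\mathbb F_2^p$.

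For nonnegative $\phi,\psi$ we have
$$\phi\psi\ge\min(\phi,1)\min(\psi,1)\ge1-(1-\phi)_+-(1-\psi)_+ .$$
The expectations of $(1-\phi)_+$ and $(1-\psi)_+$ are the two total variation distances from uniform, and each is at most $\eta/4$. Hence
$$\nu_1(R\mid x,y)\ge(1-\eta/2)\,\alpha(x)\beta(y).$$

If $x$ or $y$ is not heavy, then $\alpha(x)\beta(y)<2^{-k}$. Averaging over $\bar\mu$ now gives
$$\nu_1(R)\ge(1-\eta/2)\big(\nu_*(R)-2^{-k}-E_A-E_B\big), \tag{4}$$
where
$$E_A=\mathbb E_{\bar\mu}\big[\alpha(x)\beta(y)\,\mathbf 1\{\ell(x,y)\in\mathcal B_A(x)\}\big]$$
and $E_B$ is defined symmetrically.

**The address avoids the constrained cells.** Put $\rho=(5/4)^c$ and $\zeta=4\rho\,2^{-k}$. Change one coordinate at a time and apply Claim 2.2(2) and (3). This shows that $\mu_\ell\preceq_{\rho,\zeta}\mu_{\ell'}$ for all $\ell,\ell'$. Averaging over $\ell'$ gives $\mu_\ell\preceq_{\rho,\zeta}\bar\mu$.

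For each fixed $\ell$, the quantity $\alpha(x)\mathbf 1\{\ell\in\mathcal B_A(x)\}$ depends only on $x$. Claim 2.2(1) therefore applies, and
$$
\begin{aligned}
E_A&=2^{-c}\sum_\ell\mathbb E_{\mu_\ell}\big[\alpha(x)\mathbf 1\{\ell\in\mathcal B_A(x)\}\,\beta(y)\big]\\
&\le2^{-c}\rho\;\mathbb E_{\bar\mu}\big[\alpha(x)\beta(y)\,|\mathcal B_A(x)|\big]+\zeta\\
&\le(5/8)^c\,\frac{8k}{\eta^2}\,\nu_*(R)+\zeta\\
&\le\frac\eta4\,\nu_*(R)+\zeta .
\end{aligned}
$$
The last inequality uses (1). The same bound holds for $E_B$.

Substitute these bounds in (4), and use (3) together with $p\ge k$. We obtain
$$\nu_1(R)\ge(1-\eta)\,\nu_0(R)-(2+8\rho)\,2^{-k}.$$
By (2), $\rho\le52k^4$. The additive error is therefore at most $2^{-k/2}$ for sufficiently large $k$. ∎

## 4 Balancing with Binary Search

### 4.1 From one-sided domination to a balanced pair

Let $g$ be any total two-party function, and let $L=2^t-1$. Define $\mathrm{Search}_t(g)$ on $L$ input pairs $z_1,\dots,z_L$ by the following procedure.

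1. Set $j=0$.
2. For $i=t-1,t-2,\dots,0$: if $g(z_{j+2^i})=1$, replace $j$ by $j+2^i$.
3. Output $j\bmod2$.

The procedure is defined on all inputs, so $\mathrm{Search}_t(g)$ is total. It evaluates $g$ exactly $t$ times. If the sequence of values is $1^j0^{L-j}$, it ends at position $j$.

**Lemma 4.1.** Let $\nu_b$ be a distribution on $g^{-1}(b)$ for $b\in\{0,1\}$, and let $0<\theta<1$. Suppose that
$$\nu_1(R)\ge\theta\,\nu_0(R)-\varepsilon$$
for every rectangle $R$. Then $\mathrm{Search}_t(g)$ has a $\big(\theta^{-3},\,\theta^{-3}(\varepsilon+\theta^L)\big)$-balanced pair.

*Proof.* For $0\le j\le L$, put
$$\lambda_j=\nu_1^{\otimes j}\otimes\nu_0^{\otimes(L-j)} .$$
The function equals $j\bmod2$ on the support of $\lambda_j$. Consecutive distributions differ in one factor. So Claim 2.2(2) gives, for every rectangle $R$ and every $j<L$,
$$\lambda_{j+1}(R)\ge\theta\,\lambda_j(R)-\varepsilon. \tag{5}$$

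Let $Z=\sum_{j\text{ even}}\theta^j\ge1$, where indices range over $\{0,\dots,L\}$. Since $L$ is odd, both
$$\sigma_0=\frac1Z\sum_{j\text{ even}}\theta^j\lambda_j\qquad\text{and}\qquad\sigma_1=\frac1Z\sum_{j\text{ odd}}\theta^{j-1}\lambda_j$$
are probability distributions. They are supported on the 0-inputs and the 1-inputs, respectively.

Applying (5) to each even index gives
$$\sigma_1(R)=\frac1Z\sum_{j\text{ even}}\theta^j\lambda_{j+1}(R)\ge\theta\,\sigma_0(R)-\varepsilon .$$
Applying it to each odd index below $L$ gives
$$
\begin{aligned}
\sigma_0(R)&\ge\frac1Z\sum_{\substack{j\text{ odd}\\ j<L}}\theta^{j+1}\lambda_{j+1}(R)\\
&\ge\frac{\theta^3}Z\sum_{\substack{j\text{ odd}\\ j<L}}\theta^{j-1}\lambda_j(R)-\varepsilon\\
&\ge\theta^3\sigma_1(R)-\theta^L-\varepsilon .
\end{aligned}
$$
In the last line, the omitted term $j=L$ costs at most $\theta^{L+2}\le\theta^L$. Rearranging the two inequalities proves the lemma. ∎

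Combining the two steps gives the following conversion.

**Theorem 4.2.** Let $G,m,s,k,\eta$ be as in Section 3. There is a total function $F$ with $s^{O(1)}$ input bits per player such that:

1. $F$ has a $(1+4\eta,\,2^{-k/3})$-balanced pair.
2. $\mathrm Q^{pub}(F)=O\big((\mathrm Q^{pub}(G)+1)\log^2k\log\log k\big)$.

*Proof.* Let $f$ be the function of Section 3. Take the least $t$ with $L=2^t-1\ge k/\eta$, and put $F=\mathrm{Search}_t(f)$. Then $L=O(k^2)$ and $t=O(\log k)$. Each player receives $L(cm+2^cp)$ bits. This is $s^{O(1)}$, because $k\le2m\le2s$.

Apply Lemmas 3.3 and 4.1 with $\theta=1-\eta$ and $\varepsilon=2^{-k/2}$. We have $\theta^L\le e^{-k}$. Since $\eta\le1/10$, we also have $\theta^{-3}\le1+4\eta\le1.4$. The additive error is at most
$$1.4\,(2^{-k/2}+e^{-k})\le2^{-k/3}$$
for large $k$. This proves (1).

For (2), the players run the search, evaluating each queried instance of $f$ by Claim 3.2 with $\gamma=1/(10t)$ and announcing its result. The total error is at most $1/10$. The total cost is
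$$O\big((\mathrm Q^{pub}(G)+1)\,t\,c\log(ct)\big).$$
Both $c$ and $t$ are $O(\log k)$. ∎

*Proof of Theorem 1.3.* By Lemma 2.3(2), $G$ has a $(5/4,2^{-k})$-balanced pair with $k=\Theta(K)$. Apply Theorem 4.2 with $\eta=1/10$. The resulting pair has multiplicative factor $1.4<3/2$. Lemma 2.3(1) then gives $\mathrm{Post}(F)\ge k/3-3=\Omega(K)$. ∎

### 4.2 An explicit separation

We use an integer version of the Vector in Subspace problem [Raz99, KR11].

Let $d$ be even and put $T=100d$. Alice holds $v\in\{-T,\dots,T\}^d$. Bob holds a symmetric $d\times d$ matrix $W$ with entries in $\{-T,\dots,T\}$. Define
$$G_d(v,W)=b\iff v\ne0\ \text{ and }\ \|Wv-(-1)^bTv\|_2\le T\|v\|_2/10 .$$
By the triangle inequality, the conditions for $b=0$ and $b=1$ are mutually exclusive. The function is undefined when neither holds, or when an encoding is malformed.

After padding, each player has $m=O(d^2\log d)$ bits. Squaring the inequalities shows that both the domain and the value are computable in polynomial time.

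**Lemma 4.3.** We have $\mathrm Q(G_d)=O(\log d)$. For sufficiently large $d$, the function $G_d$ has a $(5/4,2^{-k})$-balanced pair with $k=\Theta(d^{1/3})$.

*Proof.* Alice sends the state $v/\|v\|_2$. Bob measures the projection onto the span of the eigenvectors of $W$ with positive eigenvalues. He outputs 0 on that outcome, and 1 otherwise.

Suppose that $G_d(v,W)=b$. Every eigenvalue associated with the wrong outcome is at distance at least $T$ from $(-1)^bT$. The corresponding component of $v$ therefore has norm at most $\|v\|_2/10$. The error is at most $1/100$.

For the balanced pair, first consider continuous inputs. Under both distributions, Bob receives a uniformly random subspace $H$ of dimension $d/2$. Alice receives a uniform unit vector $u\in H$ under $\tau_0$, and a uniform unit vector $u\in H^\perp$ under $\tau_1$. In both cases her marginal distribution is $\omega$.

Let $A\times B$ be a measurable rectangle, and let $\xi$ be as in Theorem 2.4. If $\omega(A)<\xi$, then $\tau_b(A\times B)<\xi$ for both $b$. Otherwise, apply that theorem to $H$ and to $H^\perp$, each of which is uniformly distributed. For both $b$,
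$$0.9\,\omega(A)\Pr[H\in B]-\xi\;\le\;\tau_b(A\times B)\;\le\;1.1\,\omega(A)\Pr[H\in B]+\xi .$$
In either case,
$$\tau_b(A\times B)\le\tfrac{11}{9}\,\tau_{1-b}(A\times B)+3\xi. \tag{6}$$

We now round the inputs. Let $S$ be the symmetric orthogonal matrix that equals $I$ on $H$ and $-I$ on $H^\perp$. Alice rounds each entry of $Tu$ to a nearest integer, obtaining $v$. Bob rounds each entry of $TS$ by a fixed rule, obtaining a symmetric matrix $W$. Then
$$\|v-Tu\|_2\le\sqrt d/2,\qquad\|W-TS\|_{\mathrm{op}}\le d/2,\qquad\|v\|_2\ge99d .$$
Under $\tau_b$ we have $Su=(-1)^bu$. Hence
$$
\begin{aligned}
\|Wv-(-1)^bTv\|_2&\le\|(W-TS)v\|_2+T\,\|(S-(-1)^bI)(v-Tu)\|_2\\
&\le\tfrac d2\|v\|_2+T\sqrt d\\
&\le T\|v\|_2/10 .
\end{aligned}
$$
So the rounded distribution is supported on $G_d^{-1}(b)$.

Each player rounds only their own input, so the preimage of a rectangle is a measurable rectangle. Thus (6) also holds for the rounded distributions. Take $k=\lfloor\log(1/(3\xi))\rfloor$. ∎

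*Proof of Theorem 1.2.* Apply Theorem 4.2 to $G_d$, with $k$ from Lemma 4.3 and $\eta=1/k$. The input length satisfies $d\le n\le d^{O(1)}$. In particular, $k\ge n^{\delta'}$ for an absolute constant $\delta'>0$ and all large $d$. The definition of $F$ gives a polynomial-time algorithm for it.

Lemma 4.3, Theorem 4.2(2) and Newman's argument give
$$\mathrm Q(F)=O(\log d\cdot\log^2k\log\log k+\log n)=O(\log^3n\log\log n).$$
Theorem 4.2(1) gives a $(1+4/k,\,2^{-k/3})$-balanced pair. This proves item (3) with $\delta=\delta'/2$ for large $d$. Item (2) follows from Lemma 2.3(1). ∎

### 4.3 Consequences

In this subsection, $F$ is the function of Theorem 1.2.

**Approximate rank and rectangles.** A quantum protocol of cost $q$ without entanglement gives approximate rank $2^{O(q)}$ [BdW01]. Thus $F$ has approximate rank $2^{O(\log^3n\log\log n)}$, although all its large rectangles are nearly balanced.

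The balance cannot be exponentially precise. The protocol also gives an entrywise $1/3$-approximation of $F$ by a linear combination of rectangles with total weight $2^{O(q)}$ [LS09]. Its expectations under $\sigma_1$ and $\sigma_0$ differ by at least $1/3$. Hence some rectangle satisfies $|\sigma_1(R)-\sigma_0(R)|\ge2^{-O(q)}$. The relative error $n^{-\delta}$ in Theorem 1.2(3) therefore cannot be made smaller than inverse quasipolynomial.

**Adaptive access to classical proofs.**

**Corollary 4.4.** Suppose that $F$ is computed by a decision tree of depth $j\ge1$ whose queries are total two-party functions of postselected cost at most $C$. Then
$$j\,2^j\,(C+1)=\Omega(n^\delta).$$
In particular, if each query or its complement has a polylogarithmic Merlin–Arthur protocol, then $j=\Omega(\log n)$.

*Proof.* Run the protocol for each query $j+2$ times, and abort unless all runs output the same bit. This reduces the conditional error to at most $2^{-j-2}$, at cost $O(j(C+1))$.

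Do this independently for all of the fewer than $2^j$ nodes, and abort if any node aborts. Conditioned on not aborting, the nodes remain independent, and all their answers are correct with probability at least $3/4$. Thus $\mathrm{Post}(F)=O(j2^j(C+1))$.

The last statement uses $\mathsf{MA}^{cc}\subseteq\mathsf{PostBPP}^{cc}$ [GPW18] and closure under complement. ∎

This bound on the depth is tight for our construction, provided the legality circuit has a wire for each value $G_d(x_i,y_i)$. To prove that $f=1$, Merlin names an address $\ell$. The players test that cell $\ell$ is valid and that its value wires spell $\ell$. So $F$ is computed by $O(\log n)$ adaptive Merlin–Arthur queries. A total function outside the communication polynomial hierarchy would need a different construction.

**AND-functions.** An elementary embedding shows that the equivalence in [BBCDL26] must depend on the number of variables.

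**Corollary 4.5.** For infinitely many $N$, there is a total function $h:\{0,1\}^N\to\{0,1\}$ such that
$$\mathrm Q(h\circ\mathrm{AND}_2)=(\log\log N)^{O(1)}\qquad\text{and}\qquad\mathrm{Post}(h\circ\mathrm{AND}_2)=(\log N)^{\Omega(1)}.$$

*Proof.* Index the variables of $h$ by the disjoint union of two copies $X,Y$ of $\{0,1\}^n$, so that $N=2^{n+1}$. If the zeros of $z$ are exactly one position $a\in X$ and one position $b\in Y$, put $h(z)=F(a,b)$. Otherwise put $h(z)=0$.

Give Alice a single zero at $a$ and Bob a single zero at $b$. This exhibits $F$ as a submatrix of $h\circ\mathrm{AND}_2$, and proves the lower bound.

For the upper bound, the zero set of the coordinatewise AND is the union of the players' zero sets. Each player announces whether they have no zero, one zero, or several zeros in each of $X$ and $Y$. They reject if either player has several zeros on one side, or if neither has a zero on some side.

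On any side where both players have a zero, they test equality of the positions by fingerprinting, and reject if the positions differ. This costs $O(\log n)$ bits.

The union is now a pair $\{a,b\}$, except with small error probability. If one player knows both positions, that player computes the answer. Otherwise they run the quantum protocol for $F$, exchanging roles if necessary. After constant amplification, the total cost is $O(\mathrm Q(F)+\log n)=(\log\log N)^{O(1)}$. ∎
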